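\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{Optimal Rates in the Vector-Valued \\ Almost Sure Invariance Principle \\ for Hyperbolic Dynamical Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

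\begin{document}
\maketitle

\begin{abstract}
We show that Birkhoff sums of vector-valued H\"older observables can be coupled with a Brownian motion up to an error $O(\log N)$, for Axiom~A diffeomorphisms and flows and for systems modelled by Young towers with exponential tails. The full Koml\'os--Major--Tusn\'ady inequality holds, and the rate is optimal for every observable with nonzero variance. The scalar case was conjectured by Cuny, Dedecker, Korepanov and Merlev\`ede. We also determine the optimal rate for heavier tails.

In particular, a particle in the planar periodic Lorentz gas with finite horizon stays within $O(\log T)$ of a Brownian path up to time $T$.
\end{abstract}

\section{Introduction}

An almost sure invariance principle (ASIP) couples a random process with a Brownian motion so that their trajectories remain close. For sums of IID random variables, the size of the error was found by Koml\'os, Major \& Tusn\'ady~\cite{KMT,Major}. It is $O(\log N)$ given an exponential moment, and $o(N^{1/p})$ given a moment of order $p>2$. The extension to $\R^d$ is due to Einmahl~\cite{Einmahl} and Zaitsev~\cite{Zaitsev}.

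Melbourne \& Nicol~\cite{MN} proved the $\R^d$-valued ASIP for Young towers with return time $R\in L^p$, $p>2$, with any error exponent larger than $(\frac1p+2d+3)/(4d+7)$. Gou\"ezel~\cite{Gouezel} obtained exponents independent of $d$ and approaching $\frac14$. For $d=1$, building on~\cite{BLW}, Korepanov~\cite{Korepanov} reached $o(N^\epsilon)$ for exponential tails. Cuny, Dedecker, Korepanov \& Merlev\`ede, also for $d=1$, proved the rate $o(N^{1/p})$ for $R\in L^p$~\cite{CDKMslow,CDKMhyp} and $O((\log N)^{1+1/\gamma})$ for tails $e^{-cn^\gamma}$~\cite{CDKMquick}. In~\cite[Section~1]{CDKMquick} they conjectured that their bound $O((\log N)^2)$ can be reduced to $O(\log N)$, for the doubling map and more generally for exponential tails. Recently, Li \& Wu~\cite{LiWu} treated vector-valued observables of maps and flows. They obtained $o(N^{1/p})$ for $R\in L^p$, and $o(N^\epsilon)$ for exponential tails and for the Lorentz gas.

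Here we prove the conjecture, in every dimension and for flows as well as maps. It is one case of a theorem which gives the optimal rate for all moment conditions from $L^p$, $p>2$, up to exponential.

\subsection{Statement of the main results}

\begin{defn}
An $\R^d$-valued process $S_t$, indexed by $t\in\N$ or $t\in[0,\infty)$, satisfies the {\em ASIP with rate $\beta(t)$} if it can be coupled with a (possibly degenerate) Brownian motion $W$ so that
\[
|S_t-W(t)|\le C\beta(t)+Z\quad\text{for all $t$},
\]
where $C$ is a constant and $Z<\infty$ a.e. It satisfies the {\em KMT inequality} if this holds with $\beta(t)=\log(2+t)$ and $\E e^{cZ}<\infty$ for some $c>0$. In that case a single coupling gives
\[
\PP\Bigl(\sup_{t\le T}|S_t-W(t)|>C\log(2+T)+x\Bigr)\le C'e^{-cx}\quad\text{for all $T,x\ge0$}.
\]
\end{defn}

We write $S_N=\sum_{j<N}\phi\circ f^j$ for a map and $S_T=\int_0^T\phi\circ f_t\,dt$ for a flow. The initial condition is distributed according to the invariant measure.

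\paragraph{Axiom~A diffeomorphisms and flows}

\begin{thm}\label{thm-A}
Consider a nontrivial hyperbolic basic set of a diffeomorphism or flow, with the equilibrium state of a H\"older potential. For every mean zero H\"older observable $\phi$ with values in $\R^d$, the process $S_t$ satisfies the KMT inequality. In particular, $S_t=W(t)+O(\log t)$ a.e.
\end{thm}

\paragraph{Nonuniformly hyperbolic systems}
A {\em gauge} is an increasing homeomorphism $H$ of $[0,\infty)$ such that, for some $p>2$ and all large $x$,
\begin{equation}\label{eq-gauge}
x^{-p}H(x)\ \text{is nondecreasing},\qquad x^{-1}\log H(x)\ \text{is nonincreasing}.
\end{equation}

\begin{thm}\label{thm-NUH}
Let $f$ be nonuniformly hyperbolic or nonuniformly expanding in the sense of Young~\cite{Young98,Young99}, with return time $R$. (Only conditions (A1), (A2) of Section~\ref{sec-NUH} are needed.) Let $\phi$ be a mean zero H\"older observable with values in $\R^d$.
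\begin{itemize}
\item[(a)] If $R$ has exponential tails, then $S_t$ satisfies the KMT inequality.
\item[(b)] If $H$ is a gauge and $H(cR)$ is integrable for some $c>0$, then $S_t$ satisfies the ASIP with rate $H^{-1}(t)$.
\end{itemize}
The same is true for suspension flows over $f$ with bounded H\"older roof function.
\end{thm}

\begin{rmk}
Tails $O(e^{-cn^\gamma})$, $0<\gamma\le1$, give the rate $(\log t)^{1/\gamma}$. If $R\in L^p$, $p>2$, then there is a gauge with $H(R)\in L^1$, $x^{-p}H(x)\to\infty$ and $xH'(x)\le(p+1)H(x)$ for large $x$. So we recover the rate $o(t^{1/p})$ of~\cite{LiWu}, by a different method. As in~\cite{CDKMhyp}, contraction along stable leaves is required only at return times.
\end{rmk}

\paragraph{Application to Lorentz gases}
Consider a periodic array of disjoint scatterers in the plane, with $C^3$ boundaries of positive curvature and with finite horizon. Let $q(t)$ be the position of a particle whose initial state has the Liouville distribution on one cell.

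\begin{thm}\label{thm-lorentz}
The process $q(t)$ satisfies the KMT inequality with a nondegenerate planar Brownian motion. In particular, $q(T)=W(T)+O(\log T)$ a.e.
\end{thm}

The error was $O(T^{7/15+\epsilon})$ in~\cite{MN} and $o(T^\epsilon)$ in~\cite{LiWu}.

\subsection{Optimality and consequences}

\begin{thm}\label{thm-sharp}
(a) Let $\phi\ne0$ be bounded, and let $W$ be a Brownian motion with covariance $\Sigma$. For every coupling,
\[
\liminf_{N\to\infty}\frac{\max_{n\le N}|S_n-W(n)|}{\log N}\ge\frac{\|\Sigma\|}{8|\phi|_\infty}\quad\text{a.e.}
\]
(b) Let $f$ be a Young tower with return time $R$ and let $H$ be a gauge. All mean zero H\"older observables on the tower satisfy the ASIP with rate $H^{-1}(t)$ if and only if $H(cR)$ is integrable for some $c>0$.
\end{thm}

The KMT inequality also gives the rate $O(N^{-1/2}\log N)$ in the $d$-dimensional functional central limit theorem, in the Prokhorov metric and in every Wasserstein metric of finite order. Compare~\cite{Fleming,LiWu}.

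We briefly describe the method. Cut time into blocks of length $b\asymp\log N$ and add independent Gaussian noise of variance $b$ to the partial sums at the ends of the blocks. This costs only $O(\log N)$. The key step, Proposition~\ref{prop-blocks}, shows that the noisy process is close {\em in total variation} to a random walk with IID smooth steps, plus local errors that do not accumulate. Nothing is discarded between the blocks. We couple the smooth walk with a Brownian motion by the dyadic scheme of~\cite{KMT}, using Gaussian isoperimetry and Kantorovich duality in place of quantile transforms. Twisted transfer operators and auxiliary noise were used for the ASIP by Gou\"ezel~\cite{Gouezel}. Dyadic schemes for smooth distributions in $\R^d$ appear in~\cite{Einmahl,GZ}. No earlier strong approximation theorem is used in the proofs.

Section~\ref{sec-KMT} contains a coupling theorem under spectral hypotheses. Section~\ref{sec-GM} deduces the ASIP for two-sided Gibbs-Markov shifts. The results stated above are proved in Section~\ref{sec-app}.

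\paragraph{Notation}
We write $x\ll y$ for $x\le Cy$, and $x\asymp y$ for $x\ll y\ll x$. Constants $c,C>0$ may change from line to line. The pairing $\langle\,,\rangle$ on $\C^d$ is bilinear. Couplings with a common marginal are glued without comment.

\section{A KMT inequality under spectral hypotheses}\label{sec-KMT}

\subsection{Statement of the inequality}

Let $T$ be a measure-preserving map of a standard probability space $(\Lambda,\mu)$, with transfer operator $L$. Let $X\in L^2(\Lambda,\R^d)$ have mean zero and put $S_n=\sum_{j<n}X\circ T^j$. Let $K,D\ge1$, and let $\cB\subset L^1$ be a complex Banach space containing the constants. We make the following assumptions.
\begin{itemize}
\item[(H1)] $\|1\|\le K$, and $|\int v\,d\mu|\le K\|v\|$, $|v|_1\le D\|v\|$ for $v\in\cB$.
\item[(H2)] $\|L^nv-\int v\,d\mu\|\le Ke^{-n/K}\|v\|$ for $v\in\cB$, $n\ge1$.
\item[(H3)] For $z\in\C^d$, $|z|<1/K$, and $v\in\cB$, we have $e^{\langle z,X\rangle}v\in L^1$. The operators $L_zv=L(e^{\langle z,X\rangle}v)$ form an analytic family on $\cB$, with $\|L_z\|\le K$.
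\item[(H4)] $\Sigma=\lim n^{-1}\int S_nS_n^T\,d\mu$ satisfies $\Sigma\ge K^{-1}\Id$.
\end{itemize}

\begin{thm}\label{thm-KMT}
There exists $c>0$, depending only on $d$ and $K$, with the following property. For $n\ge2$ and any probability density $v$ with $\|v\|\le K$, the process $S_j$ on $(\Lambda,v\,d\mu)$ can be coupled with a Brownian motion $W$ of covariance $\Sigma$ so that
\[
\E\exp\Bigl(c\max_{j\le n}|S_j-W(j)|\Bigr)\le3(nD)^{1/2}.
\]
\end{thm}

In this section constants depend only on $d$ and $K$. By analytic perturbation theory (see for example~\cite{HH}), there is $r_0>0$ such that for $|z|<r_0$,
\begin{equation}\label{eq-pert}
L_z^n=e^{nP(z)}\Pi_z+N_z^n,\qquad\|N_z^n\|\le Ce^{-cn}.
\end{equation}
Here $\Pi_z$ is a projection of rank one and $P(z)=\frac12\langle z,\Sigma z\rangle+O(|z|^3)$. Write $\Pi_zv=\ell_z(v)h_z$ with $\int h_z\,d\mu=1$. Then $P$, $h_z$ and $\ell_z$ are analytic and bounded by $C$, and
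\[
\ell_z(h_z)=1,\qquad h_0=1,\qquad \ell_0(v)=\textstyle\int v\,d\mu.
\]
For real $z$, the operator $L_z$ is positive. Hence $P(z)$ and $\ell_{z'}(h_z)$ are real for real $z,z'$. After a linear change of coordinates we may suppose that $\Sigma=\Id$.

\subsection{Preliminaries}

Let $\gamma$ denote the standard Gaussian measure (or its density), and let $G$ be the standard normal distribution function. Write $B^\rho$ for the closed $\rho$-neighbourhood of a set $B$, and $\bar s=\min\{s,1-s\}$. The Gaussian isoperimetric inequality~\cite{Borell} states that in every dimension
\begin{equation}\label{eq-iso}
\gamma(B^\rho)\ge G\bigl(G^{-1}(\gamma(B))+\rho\bigr).
\end{equation}

\begin{lemma}\label{lem-dual}
Let $\nu_1,\nu_2$ be probability measures on a finite-dimensional normed space and let $\rho:(0,1)\to[0,\infty)$ be measurable. Suppose that $\nu_1(B)\ge s$ implies $\nu_2(B^{\rho(s)})\ge s$, for all closed $B$ and all $s\in(0,1)$. Then for each $c>0$ there is a coupling $(Y_1,Y_2)$ with $\E e^{c\|Y_1-Y_2\|}\le\int_0^1e^{c\rho(s)}ds$.
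\end{lemma}

\begin{proof}
By Kantorovich duality~\cite[Theorem~5.10]{Villani}, the minimal cost is the supremum of $\int f_1\,d\nu_1-\int f_2\,d\nu_2$ over bounded continuous functions with $f_1(y)-f_2(y')\le e^{c\|y-y'\|}$. Put $f_i^*(s)=\sup\{t:\nu_i(f_i\ge t)\ge s\}$, so that $\int f_i\,d\nu_i=\int_0^1f_i^*$. The set $B=\{f_1\ge f_1^*(s)\}$ has $\nu_1(B)\ge s$, and $f_2\ge f_1^*(s)-e^{c\rho(s)}$ on $B^{\rho(s)}$. Hence $f_1^*(s)-f_2^*(s)\le e^{c\rho(s)}$. Now integrate.
\end{proof}

\begin{lemma}\label{lem-gauss}
Let $\eta>0$ and $\alpha\ge1$. Let $q$ be a probability density on $\R^d$ with
\begin{equation}\label{eq-ratio}
|\log(q(y)/\gamma(y))|\le\min\{\eta(\alpha+|y|),\tfrac14\}\,(1+|y|^2)\quad\text{for all $y$}.
\end{equation}
Then there is a coupling $(\zeta,\zeta')$ of $q$ and $\gamma$ with $\E e^{c|\zeta-\zeta'|/\eta}\le3e^{\alpha^2}$. Moreover $\E e^{|\zeta|^2/8}\le C$.
\end{lemma}

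\begin{proof}
The last claim holds since $q(y)\ll e^{-|y|^2/4}$. By H\"older's inequality, $q(B)\ll\gamma(B)^{1/3}$ and $\gamma(B)\ll q(B)^{1/2}$ for all Borel sets $B$.

Suppose that $0<q(B)\le\frac12$ and put $r^2=\log(e/q(B))$. Then $\log(e/\gamma(B))\asymp r^2$ and $\gamma(B^c)\gg1$. Both measures have Gaussian tails, so for $k\le3$ the average of $|y|^k$ over $B$ is $O(r^k)$ with respect to either of them. Jensen's inequality, applied to the averages of $q/\gamma$ and of $\gamma/q$ over $B$, gives
\[
|\log q(B)-\log\gamma(B)|\ll\eta(\alpha+r)r^2.
\]
Let $u=G^{-1}(q(B))$ and $u'=G^{-1}(\gamma(B))$. Then $u,u'\le C$ and $1+|u|\asymp1+|u'|\asymp r$. Between $u$ and $u'$ we have $(\log G)'\gg r$. Therefore $|u-u'|\ll\eta(\alpha^2+r^2)$.

Passing to complements when $s>\frac12$, we find that whenever $q(B)=s$,
\[
|G^{-1}(s)-G^{-1}(\gamma(B))|\le\rho(s):=C\eta(\alpha^2+\log(1/\bar s)).
\]
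By~\eqref{eq-iso}, $\gamma(B^{\rho(s)})\ge s$. Since $q$ has no atoms, this also holds when $q(B)\ge s$. Apply Lemma~\ref{lem-dual} with constant $1/(2C\eta)$, noting that $\int_0^1\bar s^{-1/2}ds<3$.
\end{proof}

The next lemma is a saddle point estimate for functions which need not be densities. Let $Q$ and $A$ be bounded and analytic on a ball about $0\in\C^k$, and real for real arguments. Suppose that $A(0)=1$ and $Q(z)=\frac12\langle z,\Gamma z\rangle+O(|z|^3)$ with $\Gamma\ge\frac12\Id$. Let $J$ be the Legendre transform of $Q$ near $0$. Thus $J(0)=0$, $\nabla J(0)=0$ and $J''(s)=\Gamma^{-1}+O(|s|)$.

\begin{lemma}\label{lem-saddle}
Let $\epsilon_0$ be sufficiently small and let $0<\epsilon<\epsilon_0$. Let $\chi:\R^k\to[0,1]$ be smooth and even, equal to $1$ for $|u|\le\epsilon$ and to $0$ for $|u|\ge\epsilon_0$, with derivatives of order $j\le k+1$ bounded by $Ct^j$. Define
\[
p(y)=(2\pi)^{-k}\int e^{-i\langle u,y\rangle}\chi(u)A(iu)e^{tQ(iu)}\,du.
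\]
Then $p$ is real, $|p|\le C$ and $\int p=1$. There is $\delta_0>0$ such that, for large $t$:
\begin{itemize}
\item[(a)] for $|y|\le\delta_0t$,
\[
p(y)=(2\pi t)^{-k/2}(\det\Gamma)^{-1/2}\exp\bigl\{-tJ(y/t)+O(t^{-1/2}+|y|/t)\bigr\};
\]
\item[(b)] for each $\delta>0$, $\int_{|y|>\delta t}|p|\le C_\delta e^{-c_\delta t}$.
\end{itemize}
In particular, $|p|_1\le1+Ce^{-ct}$. The constants depend only on $k$, $\epsilon$, the radius of the ball, and the bounds for $Q$, $A$, $\chi$.
\end{lemma}

\begin{proof}
Choose $\epsilon_0$ so that $\operatorname{Re}Q(\xi+iu)\le Q(\xi)-\frac18|u|^2$ for real $\xi,u$ with $|\xi|,|u|\le\epsilon_0$. Let $U=[-\epsilon/\sqrt k,\epsilon/\sqrt k]^k$, so $\chi=1$ on $U$. The integral outside $U$ is $O(e^{-2c_1t})$, where $c_1=\epsilon^2/(16k)$.

Let $\xi$ be real and small, with $\langle\xi,y\rangle\ge0$. By Stokes' theorem we can move the contour from $iU$ to $\xi+iU$. On the lateral boundary $\{\lambda\xi+iu:0\le\lambda\le1,\,u\in\partial U\}$ the integrand is $O(e^{C|\xi|^2t-2c_1t})$. Hence
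\begin{equation}\label{eq-shift}
p(y)=(2\pi)^{-k}\int_UA(\xi+iu)e^{tQ(\xi+iu)-\langle\xi+iu,y\rangle}\,du+O(e^{-c_1t}).
\end{equation}

For (a), choose $\xi$ with $\nabla Q(\xi)=y/t$. Then $|\xi|\ll|y|/t$ and $\langle\xi,y\rangle\ge0$. After removing the term $-tJ(y/t)$, the exponent in~\eqref{eq-shift} equals $-\frac t2\langle u,\Gamma u\rangle+O(t|u|^2(|\xi|+|u|))$ and has real part at most $-t|u|^2/8$. Also $A(\xi+iu)=1+O(|\xi|+|u|)$. So the integral is
\[
e^{-tJ(y/t)}(2\pi/t)^{k/2}(\det\Gamma)^{-1/2}\bigl(1+O(|\xi|+t^{-1/2})\bigr).
\]
The additive error in~\eqref{eq-shift} is absorbed once $\delta_0$ is so small that $J(y/t)\le c_1/2$.

For (b), take $\xi=\kappa y/|y|$ with $\kappa$ small in terms of $\delta$. Then~\eqref{eq-shift} gives $|p(y)|\ll e^{-c't}$ for $|y|>\delta t$. Integration by parts gives $|p(y)|\ll(t/|y|)^{k+1}$. Use the first bound for $|y|\le e^{c't/2k}$ and the second elsewhere.

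Finally, $p>0$ on $\{|y|\le\delta_0t\}$ by (a), so the bound for $|p|_1$ follows from (b).
\end{proof}

\subsection{Blocks and smoothing}

Fix $n\ge2$ and $x\ge\log(nD)$. Let $N$ be the power of $2$ in $[n,2n)$. We use $N$ blocks of length $b=\lceil C_1x\rceil$, where $C_1$ is a large constant. A quantity is {\em small} if it is at most $C(nD)^Ce^{-cb}$, with $c,C$ independent of $C_1$. At the end we choose $C_1$ so that the finitely many small quantities that occur have sum at most $e^{-x}$.

Fix a smooth even function $\chi:\R^d\to[0,1]$, equal to $1$ for $|u|\le\epsilon$ and to $0$ for $|u|\ge2\epsilon$. Here $\epsilon>0$ is small enough for the applications of Lemma~\ref{lem-saddle} below, and is such that $9\epsilon<r_0$ and $\operatorname{Re}P(iu)\le-|u|^2/4$ for $|u|\le9\epsilon$. For $t=b,2b,4b,\dots$ define $p_t$ by its Fourier transform
\[
\hat p_t(u)=\int e^{i\langle u,y\rangle}p_t(y)\,dy=\chi(u)^{2t/b}e^{tP(iu)}.
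\]
Then $p_{2t}=p_t*p_t$, and Lemma~\ref{lem-saddle} applies to $p_t$ with $Q=P$, $A=1$.

\begin{prop}\label{prop-blocks}
The process $S_j$ on $(\Lambda,\mu)$ can be coupled with IID vectors $V_1,\dots,V_N$ of density $|p_b|/|p_b|_1$ so that, outside an event of small probability,
\[
\max_{j\le N}\Bigl|S_{jb}-\sum_{l\le j}V_l\Bigr|\le Cb.
\]
\end{prop}

\begin{proof}
If $f$ is the Fourier transform of a complex measure, let $\|f\|_*$ be the total variation norm of that measure. This norm is submultiplicative and does not increase under linear substitutions in $f$. We also use the following consequence of integration by parts. Suppose that a Banach space-valued function $w$ on $\R^k$ has derivatives up to order $k+1$ with $L^1$ norms at most $\eta$. Then $w$ is the Fourier transform of a function $\check w$ with $\int\|\check w\|\ll\eta$.

\medskip\noindent{\em Step 1: adding noise.}
Let $\xi_0,\dots,\xi_N$ be IID Gaussian vectors with covariance $b\,\Id$, independent of the dynamics. Put
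\[
Y_j=(S_{jb}+\xi_j)-(S_{(j-1)b}+\xi_{j-1}),\qquad1\le j\le N.
\]
Let $U(u)=L_{iu}^b$. This is an operator on $L^1$ for every $u\in\R^d$. With the convention $u_0=u_{N+1}=0$, the characteristic function of $(Y_1,\dots,Y_N)$ is
\begin{equation}\label{eq-char}
\int U(u_N)\cdots U(u_1)1\,d\mu\;\prod_{l=0}^Ne^{-b|u_l-u_{l+1}|^2/2}.
\end{equation}
Define $\hat g(u)=\chi(u)e^{-b|u|^2/2}$ and $U'(u)=\chi(u)^2e^{bP(iu)}\Pi_{iu}$. For $0\le j\le N$, let
\[
f_j=\int U(u_N)\cdots U(u_{j+1})\,U'(u_j)\cdots U'(u_1)1\,d\mu\;\prod_{l=0}^N\hat g(u_l-u_{l+1}).
\]
Since $\|\hat g-e^{-b|u|^2/2}\|_*\ll e^{-cb}$, the difference between~\eqref{eq-char} and $f_0$ has small norm $\|\cdot\|_*$.

\medskip\noindent{\em Step 2: factorisation.}
Define
\[
\psi(u,u')=\chi(u)\chi(u')\,\hat g(u-u')\,\ell_{iu'}(h_{iu})\,e^{b(P(iu)+P(iu'))/2}.
\]
This is the Fourier transform of a function $\nu$ on $\R^{2d}$. Lemma~\ref{lem-saddle} applies to $\nu$, with $t=b$, cutoff $\chi(u)\chi(u')\chi(u-u')$, and
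\[
Q(z,z')=\tfrac12\bigl(P(z)+P(z')+\langle z-z',z-z'\rangle\bigr),\qquad A(z,z')=\ell_{z'}(h_z).
\]
So $\nu$ is real, $\int\nu=1$ and $\|\psi\|_*=|\nu|_1\le1+Ce^{-cb}$. By induction on $j$,
\begin{equation}\label{eq-induct}
U'(u_j)\cdots U'(u_1)1\prod_{l<j}\hat g(u_l-u_{l+1})=\chi(u_j)e^{bP(iu_j)/2}h_{iu_j}\prod_{l<j}\psi(u_l,u_{l+1}).
\end{equation}
In particular, $f_N=\prod_{l=0}^N\psi(u_l,u_{l+1})$.

\medskip\noindent{\em Step 3: telescoping.}
By~\eqref{eq-induct}, both $f_{j-1}$ and $f_j$ contain the factor $\chi(u_{j-1})\hat g(u_{j-1}-u_j)$, which vanishes unless $|u_j|\le4\epsilon$. So in $f_{j-1}$ we may replace $U(u_j)$ by $\chi(u_j/4)U(u_j)$. Hence
\begin{multline}\label{eq-tele}
f_{j-1}-f_j=\prod_{l=0}^{j-2}\psi(u_l,u_{l+1})\prod_{l=j-1}^N\hat g(u_l-u_{l+1})\\
\times\int U(u_N)\cdots U(u_{j+1})\,w(u_{j-1},u_j)\,d\mu,
\end{multline}
where $w:\R^{2d}\to\cB$ is given by
\[
w(u,u')=\chi(u)e^{bP(iu)/2}\bigl(\chi(u'/4)U(u')-U'(u')\bigr)h_{iu}.
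\]
By~\eqref{eq-pert}, the operator in brackets equals
\[
\bigl(\chi(u'/4)-\chi(u')^2\bigr)e^{bP(iu')}\Pi_{iu'}+\chi(u'/4)N_{iu'}^b.
\]
The first term is supported in $\epsilon\le|u'|\le8\epsilon$, where $|e^{bP(iu')}|\le e^{-b\epsilon^2/4}$. The derivatives of the second term are controlled by Cauchy's estimates. Thus $w$ is compactly supported and its derivatives up to order $2d+1$ are $O(e^{-cb})$. It follows that $\int\|\check w(y)\|\,dy\ll e^{-cb}$.

The integral in~\eqref{eq-tele}, as a function of $(u_{j-1},\dots,u_N)$, is the Fourier transform of the image of the measure $\check w(y)(\omega)\,dy\,d\mu(\omega)$ under the map
\[
(y,\omega)\mapsto\bigl(y,S_b(\omega),S_b(T^b\omega),\dots,S_b(T^{(N-j-1)b}\omega)\bigr).
\]
By (H1), this measure has total variation $O(De^{-cb})$. (This is why no spectral information is needed for $u_{j+1},\dots,u_N$, which may be large.) Therefore
\[
\|f_{j-1}-f_j\|_*\ll De^{-cb}(1+Ce^{-cb})^N,
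\]
and $\|f_0-f_N\|_*$ is small.

\medskip\noindent{\em Step 4: coupling.}
Let $(A_j,B_j)$, $0\le j\le N$, be IID with density $|\nu|/|\nu|_1$. This density is within $Ce^{-cb}$ of $\nu$ in $L^1$. So the characteristic function of $(B_{j-1}+A_j)_{1\le j\le N}$ differs from $f_N$ by a function of small norm. Consequently there is a coupling in which $Y_j=B_{j-1}+A_j$ for all $j$, outside an event of small probability. In that case
\[
S_{jb}=\sum_{l=1}^j(A_l+B_l)+B_0-B_j+\xi_0-\xi_j.
\]
By Lemma~\ref{lem-saddle}(b) and the Gaussian tail bound, all $|B_j|$ and $|\xi_j|$ are at most $b$ outside an event of small probability. Finally, $\ell_z(h_z)=1$ gives $\psi(u,u)=\hat p_b(u)$. So the law of $A_l+B_l$ is within $Ce^{-cb}$ of that of $V_l$ in total variation, and we may couple them to agree for all $l$ outside an event of small probability.
\end{proof}

\subsection{The dyadic construction}

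\begin{prop}\label{prop-dyadic}
The vectors $V_1,\dots,V_N$ can be coupled with a standard Brownian motion $W$ so that $\max_{j\le N}|\sum_{l\le j}V_l-W(jb)|\le b$ outside an event of small probability.
\end{prop}

\begin{proof}
We choose constants $0<4\delta'<\delta<\delta_0$, first $\delta$ and then $\delta'$. For $t=2^ib$ and $|s|\le2\delta't$, put
\[
f_{t,s}(y)=(t/2)^{d/2}\,\frac{p_t(s/2+\sqrt{t/2}\,y)\,p_t(s/2-\sqrt{t/2}\,y)}{p_{2t}(s)}.
\]
Then $\int f_{t,s}=1$. Consider the ball $O_t=\{y:\sqrt{t/2}\,|y|\le\delta t/2\}$. By Taylor's formula,
\[
J(\sigma+h)+J(\sigma-h)-2J(\sigma)=|h|^2(1+O(|\sigma|+|h|)).
\]
Using this with $\sigma=s/2t$ and $h=y/\sqrt{2t}$, Lemma~\ref{lem-saddle}(a) shows that on $O_t$,
\[
|\log(f_{t,s}(y)/\gamma(y))|\ll t^{-1/2}\bigl(1+|s|t^{-1/2}+|y|\bigr)(1+|y|^2).
\]
The coefficient of $1+|y|^2$ is $O(b^{-1/2}+\delta)$, and we take $\delta$ small and $b$ large so that the resulting bound is at most $\frac18(1+|y|^2)$.

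Outside $O_t$, one of the two arguments of $p_t$ has norm greater than $\delta t/2$. Also $p_{2t}(s)\gg t^{-d/2}e^{-C\delta'^2t}$. So Lemma~\ref{lem-saddle}(b) gives $\int_{O_t^c}|f_{t,s}|\ll e^{-ct}$ when $\delta'$ is small enough. Let $q_{t,s}$ be the probability density proportional to $f_{t,s}$ on $O_t$ and to $\gamma$ outside. The normalising factor is $1+O(e^{-ct})$. Hence $q_{t,s}$ satisfies~\eqref{eq-ratio} with $\eta=Ct^{-1/2}$ and $\alpha=1+|s|t^{-1/2}$. For $|s|>2\delta't$, set $q_{t,s}=\gamma$.

In the same way, for $t=Nb$, we modify $t^{d/2}p_t(\sqrt t\,y)$ outside $\{|y|\le\delta\sqrt t\}$. This yields a density $q_*$ satisfying~\eqref{eq-ratio} with $\eta=Ct^{-1/2}$ and $\alpha=1$.

We now attach a vector $s_I$ to each dyadic subinterval $I$ of $[0,Nb]$ of length at least $b$. Couple $\zeta_*\sim q_*$ with $\zeta_*'\sim\gamma$ by Lemma~\ref{lem-gauss}, and put $s_{[0,Nb]}=\sqrt{Nb}\,\zeta_*$. Suppose that $s_I$ is defined and $|I|=2t\ge2b$. Conditionally on all previous choices, couple $\zeta_I\sim q_{t,s_I}$ with $\zeta_I'\sim\gamma$ by Lemma~\ref{lem-gauss}. (The couplings can be chosen measurably in $s_I$~\cite[Corollary~5.22]{Villani}.) Give the two halves of $I$ the values $s_I/2\pm\sqrt{t/2}\,\zeta_I$. Let $V_1',\dots,V_N'$ be the values on the intervals of length $b$. The vectors $\zeta_*',\zeta_I'$ are independent standard Gaussians. So the same recursion applied to them produces the increments of a Brownian motion $W$.

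\medskip\noindent{\em The law of $V'$.}
Let $\mathcal G=\{|y_j|\le\delta'b,\ 1\le j\le N\}$. On $\mathcal G$ we have $|s_I|\le\delta'|I|$ for all $I$, so only the unmodified parts of the densities are used. Their product telescopes, and the density of $(V_j')$ on $\mathcal G$ is $(1+O(e^{-cb}))^N\prod_jp_b(y_j)$. By Lemma~\ref{lem-saddle}, the same formula holds for the density of $(V_j)$, and $\PP((V_j)\notin\mathcal G)$ is small. Hence $(V_j)$ and $(V_j')$ can be coupled to agree outside an event of small probability.

\medskip\noindent{\em The error.}
Fix $j$. Let $I_1\supset\dots\supset I_k$, $k=\log_2N$, be the dyadic intervals of length at least $2b$ containing $[(j-1)b,jb]$. Put
\begin{alignat*}{2}
e_0&=\sqrt{Nb}\,|\zeta_*-\zeta_*'|,&\qquad\alpha_0&=0,\\
e_i&=|I_i|^{1/2}|\zeta_{I_i}-\zeta_{I_i}'|,&\qquad\alpha_i&=|I_i|^{-1/2}|s_{I_i}|.
\end{alignat*}
Only these intervals contribute to the partial sum at time $jb$, so
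\[
\Bigl|\sum_{l\le j}V_l'-W(jb)\Bigr|\le\sum_{i=0}^ke_i.
\]
By Lemma~\ref{lem-gauss} and Jensen's inequality, for $0<\kappa\le c$ the conditional expectation of $e^{\kappa e_i}$ given the earlier generations is at most $e^{C\kappa(1+\alpha_i^2)}$. Thus $\E\exp\sum_i(\kappa e_i-C\kappa(1+\alpha_i^2))\le1$, and by Cauchy-Schwarz,
\begin{equation}\label{eq-CS}
\E\exp\Bigl(\frac\kappa2\sum_ie_i\Bigr)\le\Bigl(\E\exp\Bigl(C\kappa\sum_i(1+\alpha_i^2)\Bigr)\Bigr)^{1/2}.
\end{equation}
Now $\alpha_1=|\zeta_*|$ and $\alpha_{i+1}\le(\alpha_i+|\zeta_{I_i}|)/\sqrt2$. Hence $\alpha_{i+1}^2\le\frac34\alpha_i^2+\frac32|\zeta_{I_i}|^2$, and
\[
\sum_i\alpha_i^2\le6\Bigl(|\zeta_*|^2+\sum_i|\zeta_{I_i}|^2\Bigr).
\]
Each $e^{|\zeta|^2/8}$ has conditional expectation at most $C$. So for a small fixed $\kappa$, the right-hand side of~\eqref{eq-CS} is at most $C^{k+1}\le N^{C'}$. Markov's inequality and a union bound over $j$ complete the proof.
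\end{proof}

\subsection{Proof of Theorem~\ref{thm-KMT}}

By~\eqref{eq-pert}, for real $|z|<r_0$ and $j\le b$,
\[
\int e^{\langle z,S_{i+j}-S_i\rangle}v\,d\mu=\int L_z^jL^iv\,d\mu\le Ce^{Cb}.
\]
Hence $\max_{i\le n,\,j\le b}|S_{i+j}-S_i|\le Cb$ outside an event of small probability, both for $v\,d\mu$ and for $\mu$. The same is true of $W$.

Next, $|L^bv-1|_1$ is small by (H1) and (H2). So we can couple $\omega\sim v\,d\mu$ with $\omega'\sim\mu$ so that $\omega'=T^b\omega$ outside an event of small probability. In that case
\[
S_j(\omega)-S_j(\omega')=S_b(\omega)-(S_{j+b}-S_j)(\omega).
\]
Combine these facts with Propositions~\ref{prop-blocks} and~\ref{prop-dyadic}, and fix $C_1$. For each $x\ge\log(nD)$ we obtain a coupling, depending on $x$, with
\begin{equation}\label{eq-prok}
\PP\Bigl(\max_{j\le n}|S_j-W(j)|>Cx\Bigr)\le e^{-x}.
\end{equation}

It remains to find one coupling that works for all $x$. Let $\nu_1,\nu_2$ be the laws of $(S_j)_{1\le j\le n}$ and $(W(j))_{1\le j\le n}$ on $(\R^d)^n$, with norm $\max_j|y_j|$. Suppose that $\nu_1(B)\ge s$, and take $x=\log(nD/\bar s)$. By~\eqref{eq-prok}, $\nu_2(B^{Cx})\ge s-\bar s/n$.

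Changing the vector of increments by $r$ in the Euclidean norm moves the path by at most $r\sqrt n$. So by~\eqref{eq-iso},
\[
\nu_2(B^{Cx+r\sqrt n})\ge G\bigl(G^{-1}(s-\bar s/n)+r\bigr).
\]
Since $(G^{-1})'(s)\ll1/\bar s$, the right-hand side is at least $s$ for $r=C/n$. Thus Lemma~\ref{lem-dual} applies with $\rho(s)=C_2\log(nD/\bar s)$. Taking $c=1/(2C_2)$ gives the result. \qed

\section{ASIP for Gibbs-Markov shifts}\label{sec-GM}

\subsection{Gibbs-Markov shifts and weighted Lipschitz observables}

Let $\cA$ be an at most countable alphabet, and let $\sigma$ be the shift on $\Omega=\cA^\Z$ and on $\Omega^+=\cA^\N$. Fix $\theta\in(0,1)$ and give $\Omega^+$ the metric $\theta^s$, where $s$ is the length of the common prefix. A shift-invariant probability measure $\mu$ is {\em Gibbs-Markov} if the transfer operator on $\Omega^+$ has the form
\[
Lv(y)=\sum_{a\in\cA}g_a(y)v(ay),
\]
where $g_a>0$ and the Lipschitz constants of $\log g_a$ are uniformly bounded. We use the same letter $\mu$ for the invariant measure on $\Omega$. We are free to increase $\theta$.

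Write $L^nv(y)=\sum_{w\in\cA^n}g_w(y)v(wy)$. The following estimates are standard~\cite{AD}:
\begin{gather}
C^{-1}\mu[w]\le g_w\le\|g_w\|_\Lip\le C\mu[w],\label{eq-dist}\\
\|L^nv-{\textstyle\int}v\,d\mu\|_\Lip\le Ce^{-cn}\|v\|_\Lip.\label{eq-gap}
\end{gather}
Given that $\omega_0\cdots\omega_{n-1}=w$, the sequence $(\omega_{n+j})_{j\ge0}$ has density $v_w=g_w/\mu[w]$. For the empty word, $v_w=1$.

Fix a weight $R:\cA\to[1,\infty)$, and write $R$ also for $R(\omega_0)$. A function $\Phi:\Omega\to\R^d$ is {\em weighted Lipschitz} if $|\Phi|\le CR$ and, for $n\ge0$,
\begin{equation}\label{eq-WL}
|\Phi(\omega)-\Phi(\omega')|\le CR(\omega_0)\theta^{2n}\quad\text{whenever $\omega_i=\omega_i'$ for $|i|\le n$}.
\end{equation}
Let $\Phi_n=\sum_{j<n}\Phi\circ\sigma^j$.

Let $H$ be a gauge with $\int H(R)\,d\mu<\infty$, and put $\beta=H^{-1}$. By~\eqref{eq-gauge},
\[
\log(2+t)\ll1+\beta(t)\ll1+t^{1/p},\qquad\beta(2t)\le2\beta(t)+C.
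\]
By the {\em exponential case} we mean that $H(x)=e^{\kappa x}$ for large $x$ and $\int e^{2\kappa R}d\mu<\infty$. A random variable $Z\ge0$ is {\em admissible} if it is finite a.e.\ and, in the exponential case, has an exponential moment. We write $\xi_n\preceq\beta(n)$ if $|\xi_n|\le C\beta(n)+Z$ for all $n$, with $Z$ admissible.

\begin{thm}\label{thm-GM}
Let $\Phi$ be weighted Lipschitz with mean zero. There is a coupling with a Brownian motion $W$ of covariance $\Sigma(\Phi)=\sum_{j\in\Z}\Cov(\Phi,\Phi\circ\sigma^j)$ such that $\Phi_n-W(n)\preceq\beta(n)$.
\end{thm}

Let $\cF_n$ be the $\sigma$-field generated by $\omega_j$, $j\ge n$.

\begin{lemma}\label{lem-basic}
Let $\Phi$ be weighted Lipschitz.
\begin{itemize}
\item[(a)] For large $C$, the following random variables are admissible:
\[
Z_1=\sum_{j\ge0}R(\omega_j)1_{\{R(\omega_j)>\beta(j)\}},\qquad Z_2=\sup_{n\ge0}\Bigl(\sum_{j<n}R(\omega_j)-Cn\Bigr).
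\]
In particular, $R(\omega_n)\preceq\beta(n)$.
\item[(b)] $|\E(\Phi|\cF_n)-\int\Phi\,d\mu|_\infty\ll e^{-cn}$ for $n\ge1$.
\item[(c)] Let $R':\cA\to[0,\infty)$. Suppose that $|\Phi'|\le R'$ and that $\Phi'$ satisfies~\eqref{eq-WL} with right-hand side $R'(\omega_0)\theta^n$. Then $\sum_{j\in\Z}|\Cov(\Phi,\Phi'\circ\sigma^j)|\ll\int RR'\,d\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Finiteness follows from the Borel-Cantelli lemma and the ergodic theorem. By~\eqref{eq-dist}, the conditional probability of a symbol $a$ given the preceding symbols is at most $C\mu[a]$. So in the exponential case,
\[
\E e^{\kappa Z_1}\le\prod_{j\ge0}\Bigl(1+C\int_{\{H(R)>j\}}e^{\kappa R}d\mu\Bigr)<\infty.
\]
Similarly $\E\exp(\kappa\sum_{j<n}R(\omega_j))\le C^n$, and this gives exponential tails for $Z_2$.

(b) Let $l=[(n-1)/2]$. Replace $\Phi$ by a function of $\omega_{-l},\dots,\omega_l$, with error $O(R\theta^{2l})$. By~\eqref{eq-dist}, the conditional expectation of the error is $O(\theta^{2l})$. The conditional expectation of the new function given $\cF_{l+1}$ is a linear combination of the $g_w$, with Lipschitz norm $O(|R|_1)$. Now apply~\eqref{eq-gap}.

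(c) For $j\ne0$, approximate both functions in this way with $l=[(|j|-1)/3]$. Since $\int R(\omega_0)R'(\omega_j)\,d\mu\ll|R|_1|R'|_1$, the argument in (b) bounds the covariance by $Ce^{-c|j|}|R|_1|R'|_1$. The term $j=0$ is immediate, and $|R'|_1\le\int RR'\,d\mu$.
\end{proof}

\begin{lemma}\label{lem-deg}
If $\Phi$ is scalar and weighted Lipschitz, with mean zero and $\Sigma(\Phi)=0$, then $\Phi_n\preceq\beta(n)$.
\end{lemma}

\begin{proof}
We use Gordin's decomposition~\cite{Gordin}. Put
\[
\chi=\sum_{j\ge0}\bigl(\Phi\circ\sigma^j-\E(\Phi\circ\sigma^j|\cF_0)\bigr)-\sum_{j<0}\E(\Phi\circ\sigma^j|\cF_0).
\]
By~\eqref{eq-WL} and Lemma~\ref{lem-basic}(b), $|\chi|\ll\sum_{j\ge0}\theta^jR(\omega_j)$. So $\chi\in L^2$ and $\chi\circ\sigma^n\preceq\beta(n)$. We have $\Phi=\psi+\chi-\chi\circ\sigma$, where
\[
\psi=\sum_{j\in\Z}\bigl(\E(\Phi\circ\sigma^j|\cF_0)-\E(\Phi\circ\sigma^j|\cF_1)\bigr).
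\]
The functions $\psi\circ\sigma^j$ are orthogonal, so $|\psi|_2^2=\Sigma(\Phi)=0$. Hence $\Phi_n=\chi-\chi\circ\sigma^n$.
\end{proof}

Splitting $\R^d$ into the kernel and the range of $\Sigma=\Sigma(\Phi)$, we may assume from now on that $\Sigma$ is nonsingular.

\subsection{Coupling over one time interval}

For large $x$, put
\[
N=H(x),\qquad\tau=\lceil x/\log N\rceil,\qquad\Phi^x=\Phi1_{\{R\le x\}}.
\]
By~\eqref{eq-gauge}, $\tau\asymp x/\log N$ and $x\ll N^{1/p}$. Constants below are independent of $x$. The choice of the scale $\tau$ follows the treatment of independent summands by Sakhanenko~\cite{Sakhanenko}.

\begin{prop}\label{prop-epoch}
For large $x$ and any word $w$, a sequence $\omega\in\Omega$ with law $v_w\,d\mu$ can be coupled with a Brownian motion $W$ of covariance $\Sigma$ so that
\[
\Delta=\max_{n\le N}|\Phi^x_n(\omega)-W(n)|\quad\text{satisfies}\quad\E e^{c\Delta/\tau}\le N^C.
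\]
\end{prop}

\begin{proof}
Call a random variable {\em controlled} if it satisfies a bound of this form. Sums of boundedly many controlled variables are controlled, by H\"older's inequality. So is any variable bounded by $Cx$.

\medskip\noindent{\em Step 1: finite memory.}
Let $k=\lceil\log N/\log\theta^{-1}\rceil$. Let $\omega^{(k)}$ be $\omega$ with the coordinates $i<-k$ replaced by a fixed symbol, and put
\[
\Psi(\omega)=\Phi^x(\omega^{(k)})-\int\Phi^x(\omega^{(k)})\,d\mu.
\]
By~\eqref{eq-gauge}, $\int_{\{R>x\}}R^j\,d\mu\ll x^j/N$ for $j=1,2$. Hence $|\Psi-\Phi^x|\ll x/N$, and so $\max_{n\le N}|\Psi_n-\Phi_n^x|$ is controlled.

Up to an additive constant, $\Psi-\Phi$ satisfies the hypothesis of Lemma~\ref{lem-basic}(c) with $R'=CR(1_{\{R>x\}}+\theta^k)$. Therefore $|\Sigma(\Psi)-\Sigma|\ll x^2/N$, which tends to $0$. As $\Sigma$ is nonsingular, the same bound holds for the square roots. If $B$ is a standard Brownian motion and $n\le N$, then $(\Sigma(\Psi)^{1/2}-\Sigma^{1/2})B(n)$ has standard deviation $O(x^2N^{-1/2})=O(\tau)$. So its maximum over $n\le N$ is controlled.

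It remains to couple $\Psi_n$ with a Brownian motion of covariance $\Sigma(\Psi)$. Equivalently, we consider the Birkhoff sums of $X=\Psi\circ\sigma^k$, which is a function on $\Omega^+$, with initial density $v_w\circ\sigma^k$.

\medskip\noindent{\em Step 2: the Banach space.}
We treat the first $k$ coordinates as a stable direction, in the spirit of the anisotropic spaces of~\cite{BKL}. Give $\cA^k$ the metric $\theta^s$, where $s$ is the length of the common {\em suffix}. Let $\cE$ be the Banach algebra of Lipschitz functions on $\cA^k$, with norm the sum of the supremum and the Lipschitz constant. For $v:\Omega^+\to\C$ and $y\in\Omega^+$, define
\[
\hat v(y)[\varphi]=\sum_{u\in\cA^k}g_u(y)v(uy)\varphi(u),\qquad\varphi\in\cE.
\]
Let $\cB$ consist of those $v$ for which these sums converge absolutely and $\hat v:\Omega^+\to\cE^*$ is Lipschitz. Put $\|v\|=\|\hat v\|_\Lip$.

On $\ell^1(\cA^k)$ we have $\|\cdot\|_{\cE^*}\le\|\cdot\|_{\ell^1}\le3\theta^{-k}\|\cdot\|_{\cE^*}$. Hence $\cB$ is complete and $|v|_1\le3\theta^{-k}\|v\|$. Also $\hat v[1]=L^kv$, so $|\int v\,d\mu|\le\|v\|$. By~\eqref{eq-dist}, $\|v_w\circ\sigma^k\|\le C$ for all $w$, and $\|1\|\le C$. So (H1) holds with $D=3\theta^{-k}\ll N$.

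For a word $u$, let $\varphi_u(u')$ be the value of $\varphi$ on the last $k$ letters of $u'u$. Rearranging the sums gives
\begin{align}
\widehat{L^nv}(y)[\varphi]&=\sum_{u\in\cA^n}g_u(y)\,\hat v(uy)[\varphi_u],\label{eq-Ln}\\
\widehat{L(fv)}(y)[\varphi]&=\sum_{a\in\cA}g_a(y)\,\hat v(ay)[\varphi_af_a(y)],\label{eq-Lf}
\end{align}
where $f_a(y)\in\cE$ is the function $u\mapsto f(uay)$.

Let $\|\varphi\|_\cE\le1$. Then $\|\varphi_u\|_\cE\le1$. For $u\in\cA^n$, the function $\varphi_u$ is within $2\theta^n$ in $\cE$ of a constant of modulus at most $1$. So~\eqref{eq-Ln} and~\eqref{eq-dist} give
\[
\|L^nv\|\ll\|L^kv\|_\Lip+\theta^n\|v\|\ll\|v\|.
\]
If $\int v\,d\mu=0$, apply this with $L^nv$ in place of $v$ and use~\eqref{eq-gap}. We obtain $\|L^{2n}v\|\ll e^{-cn}\|v\|$. Thus (H2) holds uniformly in $k$.

\medskip\noindent{\em Step 3: twisted operators.}
Let $\tilde R=\min\{R,x\}$. Consider changing $u$ outside a suffix of length $s$, or changing $y$ outside a prefix of length $s'$. By~\eqref{eq-WL}, this alters $X(uay)$ by at most $C\tilde R(a)\theta^{2s}$ or $C\tilde R(a)\theta^{2s'}$ respectively. So the mixed second difference is at most $C\tilde R(a)\theta^{s+s'}$. Hence each component of $X_a$ has norm at most $C\tilde R(a)$ in the Banach algebra $\Lip(\Omega^+,\cE)$. By~\eqref{eq-Lf}, the family $L_zv=L(e^{\langle z,X\rangle}v)$ is entire on $\cB$, and its derivatives of order $j\le2$ have norm at most
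\begin{equation}\label{eq-deriv}
C\int\tilde R^2e^{C|z|\tilde R}\,d\mu.
\end{equation}
For large $t\le x$, \eqref{eq-gauge} gives $t/\tau\le\log H(t)$ and $t^2\ll H(t)^{2/p}$. Since $p>2$, there is $c>0$ such that for $|z|\le c/\tau$ the integrand is $O(1+H(R))$. So~\eqref{eq-deriv} is bounded uniformly in $x$.

After decreasing $c$, perturbation theory gives~\eqref{eq-pert} for $|z|\le c/\tau$. The resolvent formula for $\Pi_z$ shows that $\Pi_z$ and the second derivatives of $P$ are uniformly bounded there. As $X$ has mean zero, $|P(z)|\ll|z|^2$. Hence
\begin{equation}\label{eq-power}
\|L_z^j\|\le C\quad\text{for $|z|\le c/\tau$ and $j\le\tau^2$}.
\end{equation}

\medskip\noindent{\em Step 4: rescaling.}
Consider the map $T=\sigma^{\tau^2}$ and the observable $\tau^{-1}X_{\tau^2}=\tau^{-1}\sum_{j<\tau^2}X\circ\sigma^j$. The twisted operators are $L_{z/\tau}^{\tau^2}$ and the covariance is $\Sigma(\Psi)$. So (H1)--(H4) hold with $K$ independent of $x$ and $D\ll N$.

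Apply Theorem~\ref{thm-KMT} with $n=\lceil N\rceil$ and rescale the Brownian motion. We obtain a Brownian motion $W'$ of covariance $\Sigma(\Psi)$ such that $\max_{j\le N}|X_{j\tau^2}-W'(j\tau^2)|$ is controlled. By~\eqref{eq-power}, $\E\exp(c|X_{i+j}-X_i|/\tau)\le C$ for all $i$ and all $j\le\tau^2$. The same holds for $W'$. Summing over the at most $N$ intermediate times shows that $\max_{n\le N}|X_n-W'(n)|$ is controlled.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-GM}}

Fix a large $i_0$. Put $N_i=H(2^i)$ and $n_i=[N_i]$ for $i\ge i_0$, and $n_{i_0-1}=0$. We construct the symbols $\omega_j$, $j\ge0$, and the Brownian motion $W$ inductively.

Suppose that they have been constructed up to time $n_{i-1}$, and let $w=\omega_0\cdots\omega_{n_{i-1}-1}$. Conditionally on everything so far, sample $(\omega^i,W^i)$ from Proposition~\ref{prop-epoch} with this $w$ and with $x=2^i$. Let $\Delta_i$ be the corresponding error. Put $\omega_{n_{i-1}+j}=\omega^i_j$ for $0\le j<n_i-n_{i-1}$, and continue $W$ on $[n_{i-1},n_i]$ using the increments of $W^i$.

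By the definition of $v_w$, the resulting sequence has law $\mu$. The conditional law of $W^i$ does not depend on the past, so $W$ is a Brownian motion. Finally, sample the negative coordinates of $\omega$ from their conditional law.

For $0\le j<l=n_i-n_{i-1}$, \eqref{eq-WL} gives
\[
|\Phi^{2^i}(\sigma^{n_{i-1}+j}\omega)-\Phi^{2^i}(\sigma^j\omega^i)|\ll2^i(\theta^j+\theta^{l-j}).
\]
The sum over $j$ is $O(2^i)$. If $j<n_i$ and $R(\omega_j)>2^i$, then $R(\omega_j)>\beta(j)$. So the terms removed by all the truncations add up to $O(Z_1)$. Put $\Delta_i'=(\Delta_i-C_32^i)^+$, where $C_3$ is large. For $n_{i-1}\le n\le n_i$ we obtain
\[
|\Phi_n-W(n)|\ll2^i+Z_1+\sum_{j\ge i_0}\Delta_j',\qquad\text{and}\quad2^i\ll1+\beta(n).
\]
By Markov's inequality, conditionally on the earlier stages,
\[
\PP(\Delta_i'>t)\le N_i^{-1}\exp(-ct2^{-i}\log N_i)\quad\text{for $t\ge0$}.
\]
Since $\sum N_i^{-1}<\infty$, almost surely only finitely many $\Delta_i'$ are nonzero. In the exponential case, $2^{-i}\log N_i=\kappa$. Then $e^{c\kappa\Delta_i'/2}$ has conditional expectation at most $1+N_i^{-1}$, so $\sum\Delta_i'$ has an exponential moment. \qed

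\begin{cor}\label{cor-iid}
Sums of IID mean zero random vectors with an exponential moment satisfy the KMT inequality.
\end{cor}

\begin{proof}
Restrict to the range of the covariance matrix. Theorem~\ref{thm-KMT} applies to the shift on $(\R^d)^\N$, with $\cB$ the space of constants. Concatenate independent couplings over intervals with $N_i=e^{2^i}$, as above.
\end{proof}

This is the known result of~\cite{KMT,Zaitsev}. We record it for use in the next section.

\section{Applications to nonuniformly hyperbolic systems}\label{sec-app}

\subsection{Nonuniformly hyperbolic maps and flows}\label{sec-NUH}

Let $f:M\to M$ be a measurable map of a bounded metric space. Let $\Lambda\subset M$ have a partition $\{\Lambda_a\}_{a\in\cA}$, and let $R:\Lambda\to\Z^+$ be constant on its elements. Suppose that $F=f^R$ maps $\Lambda$ to itself and preserves a probability measure $\mu_\Lambda$ for which $R$ is integrable. The invariant measure $m$ on $M$ is the normalisation of $\sum_{\ell\ge0}f^\ell_*(\mu_\Lambda|_{\{R>\ell\}})$. The {\em itinerary} of $y\in\Lambda$ lists the partition elements containing $y,Fy,F^2y,\dots$. We assume:
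\begin{itemize}
\item[(A1)] The law of the itinerary is a Gibbs-Markov measure $\mu$.
\item[(A2)] There are $C>0$ and $\alpha\in(0,1)$ such that if the itineraries of $y,y'$ agree at times $0,\dots,2n$, then
\[
d(f^\ell F^ny,f^\ell F^ny')\le C\alpha^n\quad\text{for $0\le\ell<R(F^ny)$}.
\]
\end{itemize}
These conditions hold for the systems of Young~\cite{Young98,Young99} considered in~\cite{MN}. Indeed, (A1) is the Gibbs-Markov property of the quotient of $F$ along stable leaves. Condition (A2) follows from contraction along stable leaves and backward contraction along unstable leaves, on comparing $y$ and $y'$ with the point $W^s(y)\cap W^u(y')$. The conditions also hold in the setting of~\cite[Section~2]{CDKMhyp}.

Let $f_t$ be the suspension flow with roof function $h>0$, and let $\phi$ be a bounded mean zero observable. We require only that $h$ and $z\mapsto\int_0^{h(z)}\phi(f_tz)\,dt$ are bounded, and uniformly H\"older on the pairs of points appearing in (A2). This covers H\"older data. The map $f$ corresponds to $h=1$ with $\phi$ constant along fibres, so it suffices to treat flows.

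\begin{proof}[Proof of Theorem~\ref{thm-NUH}]
In case (b), replace $H$ by the gauge $H(c\,\cdot)$. In case (a), choose $\kappa$ so that we are in the exponential case. We must show that $S_t-W(t)\preceq\beta(t)$.

\medskip\noindent{\em Step 1: coding.}
Define $r=\sum_{\ell<R}h\circ f^\ell$ and $\Phi(y)=\int_0^{r(y)}\phi(f_ty)\,dt$ on $\Lambda$. Then $\int\Phi\,d\mu_\Lambda=0$. Given $\omega\in\Omega$, choose $y_n$ with itinerary beginning $\omega_{-n},\dots,\omega_n$. By (A2), $(\Phi,r)(F^ny_n)$ converges exponentially fast. The limit is a weighted Lipschitz function on $\Omega$, for suitable $\theta$, which we again call $(\Phi,r)$. By stationarity and (A2), the process $(\Phi,r,R)\circ\sigma^j$, $j\ge0$, under $\mu$ has the same law as $(\Phi,r,R)\circ F^j$ under $\mu_\Lambda$.

Let $\bar r=\int r\,d\mu$. The stationary flow starts at height $u\in[0,r)$ above a point whose law is weighted by $r/\bar r$. So we may work with $\mu'=\bar r^{-1}r\,d\mu$ on $\Omega$. Since $r\in L^2$, the variables $Z_1,Z_2$ are also admissible for $\mu'$, by Cauchy-Schwarz. Define $n=n(t)$ by $r_n\le t+u<r_{n+1}$. Then, uniformly in $t$,
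\begin{equation}\label{eq-lap}
|S_t-\Phi_n|+|t-r_n|\ll R(\omega_0)+R(\omega_n)\preceq\beta(n).
\end{equation}

\medskip\noindent{\em Step 2: change of measure.}
By Lemma~\ref{lem-basic}(b), the restrictions of $\mu$ and $\mu'$ to $\cF_j$ are at total variation distance $O(e^{-cj})$. Goldstein's maximal coupling theorem~\cite{Goldstein} provides $\omega\sim\mu$, $\omega'\sim\mu'$ and a random time $T$ such that $\omega_j=\omega_j'$ for $j\ge T$, and such that $\PP(T>j)$ is at most this distance. By~\eqref{eq-WL}, for every $n$ the values of $(\Phi_n,r_n)$ at $\omega$ and $\omega'$ differ by at most a constant multiple of
\[
\sum_{j<T}(R(\omega_j)+R(\omega_j'))+\sum_{j\ge T}\theta^{j-T}R(\omega_j)\ll1+T+Z_2(\omega)+Z_2(\omega').
\]
This is admissible. Apply Theorem~\ref{thm-GM} to $(\Phi,r-\bar r)$. We obtain, under $\mu'$, a Brownian motion $B=(B',B'')$ in $\R^d\times\R$ with
\begin{equation}\label{eq-joint}
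\Phi_n-B'(n)\preceq\beta(n),\qquad r_n-U(n)\preceq\beta(n),
\end{equation}
where $U(s)=\bar rs+B''(s)$.

\medskip\noindent{\em Step 3: change of time.}
We sample $B'$ at the passage times of $U$. This device is used by Li \& Wu~\cite{LiWu}; related arguments are in~\cite{MR,BS}.

For $\epsilon>0$, the variable $\sup_{s\ge0}(|B(s)-B(n)|-\epsilon|s-n|)$ has exponential tails, uniformly in $n$. By a union bound, there is $Z$ with an exponential moment such that
\begin{equation}\label{eq-mod}
|B(s)-B(n)|\le\epsilon|s-n|+C\log(2+n)+Z\quad\text{for all $n\in\N$, $s\ge0$}.
\end{equation}
Take $\epsilon=\bar r/2$ and let $\tau_j=\inf\{s:U(s)=j\}$. By the strong Markov property, $B'(\tau_j)$ is a random walk with IID steps. The time $\tau_1$ has exponential tails. So the steps have an exponential moment by~\eqref{eq-mod}, and they have mean zero by optional stopping. Corollary~\ref{cor-iid} gives a Brownian motion $W$ with
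\[
B'(\tau_j)-W(j)\preceq\log(2+j).
\]

Given $t$, let $j=[t]$ and $n=n(t)$. By~\eqref{eq-lap} and~\eqref{eq-joint},
\[
U(\tau_j)-U(n)=j-U(n)\preceq\beta(n).
\]
By~\eqref{eq-mod}, it follows first that $\tau_j-n\preceq\beta(n)$, and then that $B'(\tau_j)-B'(n)\preceq\beta(n)$. Combining these estimates, and using~\eqref{eq-mod} for $W$ to pass from $j$ to $t$, we obtain
\[
|S_t-W(t)|\le C\beta(n)+C\log(2+t)+Z
\]
with $Z$ admissible.

Finally, $t-U(n)\preceq\beta(n)$ and $U(n)\ge\bar rn/2-Z'$ with $Z'$ admissible. Since $\beta$ is sublinear, $n\le Ct+Z''$ with $Z''$ admissible. Hence $\beta(n)\preceq\beta(t)$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-A}]
By~\cite{Bowen,BR}, the system is a H\"older factor of a transitive subshift of finite type, or of a suspension over one with H\"older roof function. The equilibrium state comes from a Gibbs measure. Let $\Lambda$ be a cylinder of length one, $R$ the first return time, and $\cA$ the set of return words. Then (A1) and (A2) hold and $R$ has exponential tails. Apply Theorem~\ref{thm-NUH}(a).
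\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lorentz}]
The billiard flow on the torus is a suspension over the collision map. Young~\cite[Section~8]{Young98} showed that this map is modelled by a tower with exponential tails. Take $\phi$ to be the velocity. It has mean zero, and $S_t=q(t)-q(0)$ with $q(0)$ bounded. The free flight time and the free flight vector are bounded, and are H\"older on each domain of continuity of the collision map. In Young's construction, the pairs of points in (A2) lie in the same such domain. So Theorem~\ref{thm-NUH}(a) applies. The covariance is that of the central limit theorem for $q(t)$, which is nonsingular by~\cite{BuSi}.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
(a) This is the argument of Erd\H{o}s \& R\'enyi~\cite{ER}. Let $e$ be a unit vector with $\langle e,\Sigma e\rangle=\|\Sigma\|=\varsigma^2$. We may assume that $\varsigma>0$. Put $\kappa=\varsigma^2/(4|\phi|_\infty^2)$ and $l=\lceil\kappa\log N\rceil$.

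The interval $[0,N]$ contains $[N/l]$ disjoint intervals of length $l$. On each of them, independently, $\langle e,W\rangle$ increases by at least $\varsigma\sqrt{l\log N}$ with probability $G(-\sqrt{\log N})$. This is at least $N^{-3/5}$ for large $N$. By Borel-Cantelli, almost surely such an interval exists for all large $N$. On it $S$ changes by at most $l|\phi|_\infty$. Hence
\[
2\max_{n\le N}|S_n-W(n)|\ge(\varsigma\sqrt\kappa-\kappa|\phi|_\infty)\log N-|\phi|_\infty=\frac{\varsigma^2}{4|\phi|_\infty}\log N-|\phi|_\infty.
\]

(b) Sufficiency is Theorem~\ref{thm-NUH}(b). For the converse, let $\bar R=\int R\,d\mu$ and let $\phi=1-\bar R1_\Lambda$, where $\Lambda$ is the base of the tower. This observable is Lipschitz with mean zero. Suppose that it satisfies the ASIP with rate $\beta=H^{-1}$.

The $n$th excursion from the base starts at a time asymptotic to $\bar Rn$. During it, $S$ changes by $R(\omega_n)-\bar R$. By~\eqref{eq-mod}, $W$ changes by at most $\frac12R(\omega_n)+O(\log n)$. Hence $R(\omega_n)=O(\beta(n))$ a.e.

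Suppose that $\int H(R/A)\,d\mu=\infty$ for every $A\in\Z^+$. Then $\sum_n\mu(R>A\beta(n))=\infty$. By the lower bound in~\eqref{eq-dist} and the conditional Borel-Cantelli lemma, almost surely $R(\omega_n)>A\beta(n)$ infinitely often, for every $A$. This is a contradiction.
\end{proof}

\subsection{Open problems}

Our results do not cover time-one maps of flows, about which questions were raised in~\cite{MN}. For these maps we have no space satisfying (H1)--(H3) in general.

\begin{problem}
Does the KMT inequality hold for the time-one map of an exponentially mixing Anosov flow, or of the finite horizon Lorentz gas?
\end{problem}

The assumption $p>2$ in~\eqref{eq-gauge} is used in Steps 1 and 3 of Proposition~\ref{prop-epoch}.

\begin{problem}
Determine the optimal rate when $R$ has only a moment of the form $R^2(\log R)^q$.
\end{problem}

\end{document}
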